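\documentclass[12pt]{article}
\usepackage[a4paper,text={170mm,250mm},centering]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\R{\mathscr R}
\def\C{\mathcal C}
\def\PP{\mathcal P}
\def\EE{\mathcal E}
\def\V{\mathcal V}
\def\Z{\mathcal Z}
\def\eps{\varepsilon}
\def\Var{\operatorname{Var}}

\title{Renormalization Fixed Points and Scaling Limits\\ in Hierarchical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Long-range percolation with exponent $d+\alpha$ on the hierarchical lattice of dimension $d$ and side length $L$ has an exact renormalization map, which acts on laws of sequences of cluster volumes. Hutchcroft conjectured that below the upper critical dimension, that is for $d/3<\alpha<d$, the critical orbit converges to a non-zero fixed point. We prove that a non-zero fixed point with finite moments exists in this whole range, for every $L\ge2$, and that a monotone connecting orbit joins it to the trivial fixed point. For every such $(d,\alpha)$ and all large $L$ we prove the full conjecture, so the critical cluster volumes have a scaling limit. We also show that the upper and lower susceptibility exponents tend to $2\alpha/(d-\alpha)$ as $L\to\infty$. Convergence for small $L$ remains open. The existence proof treats renormalization as a monotone dynamical system on probability measures and applies the Dancer--Hess connecting orbit theorem in the form given by Liu, Qu, Yao and Zhi.

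\medskip
\noindent{\bf MSC2020 subject classifications:} Primary 60K35, 82B28; secondary 37C65, 60E15

\noindent{\bf Keywords:} Hierarchical percolation, renormalization group, monotone dynamical systems, connecting orbits, multiplicative coalescent
\end{abstract}

\tableofcontents

\section{Introduction}

Renormalization theory predicts that a critical system below its upper critical dimension is governed by a non-trivial fixed point of a scale transformation. In the hierarchical models of Dyson \cite{Dy} this transformation is exact. For hierarchical spin systems, non-Gaussian fixed points were constructed perturbatively by Bleher--Sinai \cite{BS} and Gaw\c{e}dzki--Kupiainen \cite{GK}, and with computer assistance in three dimensions by Koch--Wittwer \cite{KW}.

This work concerns the corresponding problem for percolation. Fix integers $d\ge1$, $L\ge2$ and an exponent $0<\alpha<d$, and put
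\[
N=L^d,\qquad a=\alpha/d,\qquad \lambda=N^{-(1+a)/2}.
\]
The hierarchical lattice $\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$ is divided into $n$-blocks: a $0$-block is a point, and an $n$-block consists of $N$ blocks of the previous level. For each $n\ge1$, two points of the same $n$-block are joined by an edge of level $n$ with probability $1-\exp(-\beta L^{-(d+\alpha)n})$, all edges being independent. Let $\beta_c$ be the threshold for the existence of an infinite cluster.

Let $X_n^\beta$ be the decreasing list of volumes of the clusters formed in an $n$-block by the edges of level at most $n$, multiplied by $\sqrt\beta\lambda^n$. Its law is $\R^n\delta_{(\sqrt\beta,0,\dots)}$, where
\begin{equation}\label{eq:R}
\R\mu=\text{law of }\C_1\big(\lambda(X^1\oplus\dots\oplus X^N)\big),\qquad X^1,\dots,X^N\text{ independent with law }\mu .
\end{equation}
Here $\oplus$ is the union of lists, and $\C_t$ is the multiplicative coalescent of Aldous \cite{Al} run for time $t$. We call the $X^i$ the \emph{children}.

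The phase transition of this model was studied by Koval--Meester--Trapman \cite{KMT} and Dawson--Gorostiza \cite{DG2}. Hutchcroft determined the order of the critical two-point function \cite{H1} and of the critical cluster volumes \cite{H2}, and showed that the upper critical dimension is $3\alpha$. For $d<3\alpha$ he proved that $(X_n^{\beta_c})_n$ is tight, with non-zero subsequential limits. Euclidean versions of his volume estimates are in \cite{H3}, and scaling limits in the Erd\H os--R\'enyi universality class were obtained by Chatterjee--Maniyar--Sen \cite{CMS}. The recursively defined graphs of \cite{ABMT} are also called hierarchical lattices, but give a different model.

The map \eqref{eq:R} was introduced in \cite{H2}. Conjecture 7.1 of that paper states that, \emph{if $d<3\alpha$, the law of $X_n^{\beta_c}$ converges to a non-zero fixed point of $\R$}. Tightness gives a compact invariant set, which need not contain a fixed point. We know of no earlier proof, for any values of the parameters, either of the convergence or of the existence of a non-zero fixed point with finite moments. Theorem \ref{thm:exist} settles the existence for all parameters. Theorem \ref{thm:conv} proves the whole conjecture for every $(d,\alpha)$ once $L$ is large.

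Our starting point is the method of Liu--Qu--Yao--Zhi \cite{LQYZ} for cooperative McKean--Vlasov equations. They view a nonlinear evolution of laws as a monotone system for a stochastic order. If two ordered equilibria lie in shrinking neighbourhoods, no connecting orbit can join them, so the Dancer--Hess theorem \cite{DH} forces a third equilibrium between them. Their version of that theorem applies to convex sets of probability measures and needs no strict monotonicity. In our setting the two stable states are the subcritical and supercritical phases, and the state between them is critical.

There are two obstacles. First, the supercritical phase lies at infinity. We therefore truncate $\R$ in a way that preserves a suitable order, the packing order. Second, when the truncation is removed, the intermediate fixed point could break up into \emph{dust}: many tiny clusters with a non-vanishing sum of squares. This is the mean-field scenario. We exclude it by showing that dust is unstable when $N^{(3a-1)/2}>1$, that is, when $d<3\alpha$.

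For large $L$ we show that one step of the critical orbit is a barely supercritical random graph. Cascades of Erd\H os--R\'enyi giants were used by Dawson--Gorostiza \cite{DG1} to study percolation as $N\to\infty$. We locate $\beta_c$ by nested intervals, as in the work of Bleher and Sinai (see \cite{Bl}), together with monotonicity. We then replace the children one at a time, in the manner of Lindeberg, to show that $\R$ expands one direction and contracts all others.

Section \ref{sec:order} sets up the order and the basic estimates. Section \ref{sec:trunc} produces fixed points of the truncated maps, and Section \ref{sec:compact} proves their compactness. Section \ref{sec:large} treats large $L$. The main results are proved in Section \ref{sec:proof}. The appendices contain the proofs of two lemmas on random graphs.

\subsection{Notations}

\begin{tabular}{@{}p{0.12\textwidth}p{0.84\textwidth}@{}}
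$\Omega$ & Non-increasing, non-negative sequences in $\ell^2$, with the $\ell^2$ metric. Lists are identified with their decreasing rearrangements. A list is \emph{finite} if it has finitely many non-zero entries.\\
$\PP(\Omega)$ & Probability measures on $\Omega$, with the weak topology.\\
$c\mu$ & The law of $cX$ when $X$ has law $\mu$.\\
$\sigma_p(x)$ & $\sum_ix_i^p$.\\
$u_x(h)$ & $h^{-1}\sum_ix_i(1-e^{-hx_i})$. It is convex and non-increasing in $h$, and $u_x(0+)=\sigma_2(x)$.\\
$\C_t(x)$ & The cluster masses of the graph in which vertex $i$ has mass $x_i$ and the edges $ij$ are present independently with probability $1-e^{-tx_ix_j}$. An edge of probability $1-e^{-J}$ is said to have \emph{rate} $J$.\\
$g$, $s_*$ & The mean-field map $g(s)=s/(N^a-s)$ and its unstable fixed point $s_*=N^a-1$.\\
$\EE$ & A non-negative random variable with $\P(\EE>s)\le e^{-s}$, which may change from line to line.
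\end{tabular}

\subsection{Main results}

We assume throughout that $d/3<\alpha<d$. In particular $N\lambda^2=N^{-a}<1<N\lambda$.

\begin{definition}
For $x,y\in\Omega$, write $x\preceq y$ (the \emph{packing order}) if there is a map $\pi\colon\mathbb N\to\mathbb N$ with $\sum_{i:\pi(i)=j}x_i\le y_j$ for all $j$. For $\mu,\nu\in\PP(\Omega)$, write $\mu\le\nu$ if they have a coupling $(X,Y)$ with $X\preceq Y$ almost surely.
\end{definition}

\begin{theorem}[Existence for every $L$]\label{thm:exist}
For every $L\ge2$ the map $\R$ has a fixed point $\mu_*\in\PP(\Omega)$ such that
\begin{enumerate}
\item $\mu_*(\{0\})=0$ and $\int\|x\|_2^p\,d\mu_*<\infty$ for all $p\ge1$;
\item there is a decreasing connecting orbit from $\mu_*$ to $\delta_0$, that is, a sequence $(\nu_n)_{n\in\mathbb Z}$ with $\nu_{n+1}=\R\nu_n\le\nu_n$ which tends to $\mu_*$ as $n\to-\infty$ and to $\delta_0$ as $n\to\infty$.
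\end{enumerate}
\end{theorem}

\begin{theorem}[Scaling limit for large $L$]\label{thm:conv}
There is $L_0=L_0(d,\alpha)$ such that, for all $L\ge L_0$, the law of $X_n^{\beta_c}$ converges to a non-zero fixed point of $\R$. The convergence holds in distribution in $\ell^p$ for every $p>2d/(d+\alpha)$.
\end{theorem}

\begin{theorem}[Susceptibility]\label{thm:gamma}
Let $K$ be the cluster of the origin. Let $\gamma^+(L)$ and $\gamma^-(L)$ be the upper and lower limits of $\log\E_\beta|K|/\log(1/(\beta_c-\beta))$ as $\beta\uparrow\beta_c$. Then
\[
\lim_{L\to\infty}\gamma^\pm(L)=\frac{2\alpha}{d-\alpha}.
\]
\end{theorem}

\begin{remark}
We do not prove convergence for $L<L_0$. We also do not prove uniqueness of the fixed point, or that the fixed points in Theorems \ref{thm:exist} and \ref{thm:conv} coincide. Since the volume exponent is $\delta=(d+\alpha)/(d-\alpha)$ \cite{H2}, Theorem \ref{thm:gamma} says that the inequality $\gamma\le\delta-1$ of \cite{H4} becomes sharp as $L\to\infty$.
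\end{remark}

Theorem \ref{thm:exist} uses no prior result on the critical model. The other two theorems use the following results of \cite{H2}.
\begin{enumerate}[label=(H\arabic*)]
\item The sequence $\E\sigma_2(X_n^{\beta_c})$ is bounded away from $0$ and $\infty$.
\item The sequence $X_n^{\beta_c}$ is tight in $\ell^p\setminus\{0\}$ for every $p>2d/(d+\alpha)$.
\end{enumerate}

\section{Packing Order and Monotone Renormalization}\label{sec:order}

We first check that $\R$ is a monotone map with compact lower order intervals. We then introduce an increasing functional that controls large clusters and dust together.

\subsection{Properties of packing order}

Call $\varphi\colon[0,\infty)\to[0,\infty)$ \emph{admissible} if $\varphi(0)=0$ and $\varphi(s)/s$ is non-decreasing.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item The relations $\preceq$ and $\le$ are closed partial orders. If $\varphi$ is admissible, then $\sum_i\varphi(x_i)$ is increasing for $\preceq$. The function $\sigma_2$ is strictly increasing.
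\item A subset of $\Omega$ is relatively compact if and only if $\sigma_2$ is bounded on it and $u_x(h)\to0$ uniformly on it as $h\to\infty$.
\item For every $\mu\in\PP(\Omega)$, the set $\{\nu:\nu\le\mu\}$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). If $\pi$ realises $x\preceq y$, then $x_i\le y_{\pi(i)}$, so
\[
\sum_i\varphi(x_i)\le\sum_{j:y_j>0}\frac{\varphi(y_j)}{y_j}\sum_{\pi(i)=j}x_i\le\sum_j\varphi(y_j).
\]
For $\varphi(s)=s^2$, equality forces $\pi$ to match the non-zero entries of $x$ bijectively with equal entries of $y$. Thus $\sigma_2$ is strictly increasing, and both relations are antisymmetric. Transitivity follows by composing maps and gluing couplings.

Suppose $x^n\to x$, $y^n\to y$, and $\pi_n$ realises $x^n\preceq y^n$. If $x_i>0$, then $\pi_n(i)$ is bounded in $n$. A diagonal subsequence and Fatou's lemma give $x\preceq y$. Closedness of $\le$ follows by taking weak limits of couplings.

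(ii). We have $\frac12\sum_ix_i(x_i\wedge h^{-1})\le u_x(h)\le\sum_ix_i(x_i\wedge h^{-1})$. If $\sigma_2(x)\le C$, then $x_i\le1/h$ for $i\ge Ch^2$, so $\sum_{i\ge Ch^2}x_i^2\le2u_x(h)$. This proves sufficiency. Necessity follows from Dini's theorem.

(iii). By (i) and (ii), the points lying below some point of a given compact set form a relatively compact set. Hence $\{\nu\le\mu\}$ is tight, and it is closed by (i).
\end{proof}

\begin{proposition}\label{prop:mono}
If $x\preceq y$ and $s\le t$, there is a coupling with $\C_s(x)\preceq\C_t(y)$. The map $\R$ is continuous and monotone, and $\R(c\mu)\le c\R\mu$ for $0<c\le1$.
\end{proposition}

\begin{proof}
The total rate of the edges between $\pi^{-1}(j)$ and $\pi^{-1}(l)$ is at most $ty_jy_l$. We can therefore couple the graphs so that $\pi$ maps clusters into clusters. This gives the first claim and monotonicity. By \cite[Proposition 5]{Al}, $\C_t(x)\in\Omega$ almost surely and its law is continuous in $x\in\Omega$. So $\R$ is continuous. The last claim holds because $\C_1(cx)$ has the law of $c\,\C_{c^2}(x)$.
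\end{proof}

\subsection{Estimates for multiplicative coalescent}

Let $S_x=\sum_i\mathsf s_ix_i$ with independent uniform signs $\mathsf s_i$, and let $\xi$ be standard Gaussian. For $b>0$ define
\[
V_b(x)=\log\E e^{bS_x^2/2}=\log\E\prod_i\cosh(\sqrt b\,\xi x_i).
\]
Inequality \eqref{eq:FK} below is a form of the Fortuin--Kasteleyn comparison between percolation and the Ising model \cite{FK}.

\begin{lemma}\label{lem:V}
The function $V_b$ is increasing, lower semicontinuous and bounded on compact sets. It satisfies
\begin{gather}
\tfrac b2\sigma_2\le V_b,\qquad V_{\theta b}\le\theta V_b\quad(0<\theta\le1),\qquad V_b(cx)=V_{c^2b}(x),\label{eq:V1}\\
V_b(x^1\oplus\dots\oplus x^m)\le\textstyle\sum_iV_{mb}(x^i).\label{eq:V2}
\end{gather}
If $b\sigma_2(y)<1$ and $b'=b/(1-b\sigma_2(y))$, then
\begin{equation}\label{eq:V3}
V_b(x\oplus y)\le V_{b'}(x)-\tfrac12\log(1-b\sigma_2(y))\le V_{b'}(x)+\tfrac{b'}2\sigma_2(y).
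\end{equation}
If $Y$ lists the cluster masses of a finite graph with masses $x_i$ and independent edges of rates $J_{ij}$, then
\begin{equation}\label{eq:FK}
\E e^{V_b(Y)}\le\E\exp\Big(\tfrac b2S_x^2+\sum_{i<j}J_{ij}\mathsf s_i\mathsf s_j\Big).
\end{equation}
For all $x\in\Omega$,
\begin{equation}\label{eq:V4}
\E e^{V_b(\C_t(x))}\le e^{V_{b+t}(x)},\qquad\text{and hence}\qquad V_b(\C_t(x))\le V_{b+t}(x)+\EE .
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity holds because $\log\cosh$ is admissible, and semicontinuity because $V_b(x)=\sup_mV_b(x_1,\dots,x_m)$. Jensen's inequality gives \eqref{eq:V1}, and $(\sum_iS_{x^i})^2\le m\sum_iS_{x^i}^2$ gives \eqref{eq:V2}. For \eqref{eq:V3}, bound $\prod_i\cosh(\sqrt b\xi y_i)$ by $e^{b\sigma_2(y)\xi^2/2}$ and absorb this factor into the Gaussian density. Applying \eqref{eq:V3} to the tails of the sequences gives boundedness on compact sets.

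Put $H=e^{bS_x^2/2}$. Given the edges, $e^{V_b(Y)}$ is the mean of $H$ conditioned on the signs being constant on clusters. This is at most the mean of $H\prod_{ij\text{ present}}(1+\mathsf s_i\mathsf s_j)$. Averaging over the edges gives
\[
\E e^{V_b(Y)}\le\E\Big[H\prod_{i<j}\big(1+(1-e^{-J_{ij}})\mathsf s_i\mathsf s_j\big)\Big].
\]
Now $H$ is a polynomial in the signs with non-negative coefficients, and all monomials have non-negative mean. So each factor can be replaced by $\cosh J_{ij}+\mathsf s_i\mathsf s_j\sinh J_{ij}$. This proves \eqref{eq:FK}, and hence \eqref{eq:V4} for finite $x$. The general case follows from continuity of the law of $\C_t(x)$ and semicontinuity of $V_b$.
\end{proof}

The next lemma collects estimates of a standard kind, namely tree-graph and ghost-field bounds \cite{AN,AB}. Its proof is in Appendix \ref{app:A}.

\begin{lemma}\label{lem:coal}
Let $x$ be finite and $Y=\C_t(x)$.
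\begin{enumerate}
\item $\Var\sigma_2(Y)\le\E\sigma_4(Y)$ and $\Var u_Y(h)\le h^{-2}\E\sigma_2(Y)$.
\item If $k=1-t\sigma_2(x)>0$, then
\[
\frac{\sigma_2(x)}k-\frac{2x_1^2}{k^4}\le\E\sigma_2(Y)\le\frac{\sigma_2(x)}k,\qquad \E\sigma_4(Y)\le\frac{3x_1^2\sigma_2(x)}{k^5}.
\]
\item If $t=1$, then $w=\E u_Y(h)$ satisfies $w\le(1+w)\,u_x(h(1+w))$.
\item If $t=1$ and $\sigma_2(x)\ge4A^2>0$, then $\P(Y_1\le A)\le2/\sigma_2(x)$.
\end{enumerate}
Moreover, for every $\beta$ the numbers $s_n=\E\sigma_2(X_n^\beta)$ satisfy
\begin{equation}\label{eq:mf}
1/s_{n+1}-1/s_*\ge N^a(1/s_n-1/s_*).
\end{equation}
\end{lemma}

\section{Truncated Fixed Points between Shrinking Neighbourhoods}\label{sec:trunc}

Here we replace $\R$ by a monotone map of a finite-dimensional simplex and find a fixed point between its two stable phases.

\subsection{Truncation and compatible cone}

Fix an integer $Q\ge1$, to be chosen in Section \ref{sec:compact}. For an integer $M\ge1$, let $\lfloor x\rfloor$ be obtained by rounding each entry of $x$ down to a multiple of $1/(QM)$. Put
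\[
\Gamma x=\begin{cases}\lfloor x\rfloor,&\sigma_1(\lfloor x\rfloor)\le M,\\(M,0,0,\dots),&\text{otherwise.}\end{cases}
\]
The second case is called \emph{overflow}. The range $\Omega_M$ of $\Gamma$ is finite, with least element $0$ and greatest element $(M,0,\dots)$. Rounding down is superadditive and $\sigma_1$ is increasing, so $\Gamma$ is increasing.

Let $\R_M\mu$ be the image of $\R\mu$ under $\Gamma$. Then $\R_M$ is a monotone polynomial map of the simplex $\PP(\Omega_M)$. By Strassen's theorem \cite{KKO}, the order on this simplex is induced by the cone of signed measures on $\Omega_M$ that give non-negative mass to every increasing set.

\begin{proposition}\label{prop:trunc}
There is $r\in(0,1/2)$ such that, for all large $M$, the map $\R_M$ has a fixed point $\mu_M\ne\delta_0$ with $\int e^{-x_1}d\mu_M>r$.
\end{proposition}

We use the following form of the Dancer--Hess theorem.

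\begin{lemma}[{\cite[Lemma 4.3]{LQYZ}}]\label{lem:DH}
Let $S$ be a compact, convex, metrizable subset of a Hausdorff locally convex space ordered by a closed cone. Suppose $S$ has a least element $p$ and a greatest element $q\neq p$. Let $\Psi\colon S\to S$ be continuous and monotone, and let it fix $p$ and $q$. Then $\Psi$ has a third fixed point, or an increasing entire orbit from $p$ to $q$, or a decreasing entire orbit from $q$ to $p$.
\end{lemma}

\subsection{Shrinking neighbourhoods of two phases}

Choose $b>2Q$ so large that
\[
\theta:=\omega(1+1/b)N^{-a}<1,\qquad\text{where }\omega=(1-2Q/b)^{-1}.
\]
Write $V=V_b$, $\V(\mu)=\int V\,d\mu$ and $\Z(\mu)=\int e^{-x_1}d\mu$. For independent children $X^i$ with law $\mu$, put
\begin{equation}\label{eq:step}
Y=\C_1\big(\lambda(X^1\oplus\dots\oplus X^N)\big),\qquad X'=\Gamma Y .
\end{equation}

\begin{lemma}\label{lem:low}
We have
\begin{equation}\label{eq:path}
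V(X')\le\theta\sum_iV(X^i)+\omega\EE .
\end{equation}
There are $\theta'<1$ and $\zeta_0>0$, independent of $M$, such that
\begin{equation}\label{eq:low}
\max\{\V(\R_M\mu),\V(\R\mu)\}\le\big(\theta'+N^2\mu(\sigma_2\ge\zeta_0)\big)\V(\mu)\qquad\text{for all }\mu\in\PP(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
We first show $V(\Gamma x)\le\omega V(x)$. Without overflow, $\Gamma x\preceq x$. With overflow, $m=\sigma_1(\lfloor x\rfloor)>M$, and $\lfloor x\rfloor$ has at most $QMm\le Qm^2$ non-zero entries. Keeping only the term in which all signs are positive gives $V(x)\ge(b/2-Q)m^2\ge V(\Gamma x)/\omega$.

Put $c=(b+1)\lambda^2$ and $W=V_c(X^1\oplus\dots\oplus X^N)$. By \eqref{eq:V4}, $V(Y)\le W+\EE$ and $\E V(Y)\le\E W$. By \eqref{eq:V1} and \eqref{eq:V2}, $\omega W\le\theta\sum_iV(X^i)$. This gives \eqref{eq:path}.

Choose $\zeta_0$ so that $\theta'=\theta/(1-cN\zeta_0)\in(0,1)$. If at most one child has $\sigma_2\ge\zeta_0$, then \eqref{eq:V3} and \eqref{eq:V1} give $\omega W\le(\theta'/N)\sum_iV(X^i)$. Otherwise, for each $i$ there is $j\ne i$ with $\sigma_2(X^j)\ge\zeta_0$. In both cases
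\[
\omega W\le\sum_iV(X^i)\Big(\frac{\theta'}N+\sum_{j\ne i}\mathbf 1\{\sigma_2(X^j)\ge\zeta_0\}\Big).
\]
Taking expectations proves \eqref{eq:low}.
\end{proof}

\begin{lemma}\label{lem:up}
There is $r\in(0,1/2)$ such that, for all large $M$, $\Z(\mu)\le r$ implies $\Z(\R_M\mu)\le r/2$.
\end{lemma}

\begin{proof}
Put $y_i=\lambda X_1^i$ and select a largest one. Let $T$ be the sum of the other $y_i$ that are not joined to it by an edge. Then $Y_1\ge\sum_iy_i-T$. Given the children, $e^T$ has mean at most $\prod_i(1+e^{y_i-y_i^2})\le3^N$. Since $X_1'\ge\min\{Y_1-1,M\}$, Jensen's inequality gives
\[
\Z(\R_M\mu)\le e\,3^N\Z(\mu)^{N\lambda}+e^{-M}.
\]
The claim follows because $N\lambda>1$.
\end{proof}

The choice of a minimal fixed point in the next proof follows \cite[Section 6]{LQYZ}.

\begin{proof}[Proof of Proposition \ref{prop:trunc}]
The orbit of $\delta_{(M,0,\dots)}$ decreases to a fixed point with $\Z\le r$. The fixed points with $\Z\le r$ therefore form a non-empty compact set. Let $q$ be a minimal element of it. Then $\Z(q)\le r/2$, while $\Z(\delta_0)=1$. Apply Lemma \ref{lem:DH} to $\R_M$ on $\{\nu\in\PP(\Omega_M):\nu\le q\}$.

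There is no orbit from $q$ to $\delta_0$, because $\{\Z\le r\}$ is a closed, positively invariant neighbourhood of $q$. Since $\mu(\sigma_2\ge\zeta_0)\le2\V(\mu)/(b\zeta_0)$, inequality \eqref{eq:low} gives $\V(\R_M\mu)<\V(\mu)$ for all $\mu\ne\delta_0$ near $\delta_0$. So there is no increasing orbit from $\delta_0$ to $q$. Hence there is a third fixed point $\mu_M\le q$, and minimality of $q$ gives $\Z(\mu_M)>r$.
\end{proof}

\section{Compactness of Truncated Fixed Points}\label{sec:compact}

The aim of this section is the following result.

\begin{proposition}\label{prop:tight}
If $Q$ is large enough, the laws $\mu_M$ are tight in $\Omega$, and $\sup_M\int V^p\,d\mu_M<\infty$ for every $p\ge1$.
\end{proposition}

We use the notation \eqref{eq:step} with $\mu=\mu_M$, so that $X'$ has the same law as each child. We write $X$ for any variable with this law. Limits are taken as $M\to\infty$, possibly along a subsequence, and $o_\P(1)$ denotes a term tending to zero in probability.

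\subsection{Bounds on large clusters and dust}

\begin{lemma}\label{lem:large}
The real variables $X_1$, $Y_1$ and $\sigma_2(X)$ are tight, and the probability of overflow tends to zero.
\end{lemma}

\begin{proof}
From $\Z(\mu_M)>r$ we get $\P(X_1<A_0)\ge r/2$, where $A_0=\log(2/r)$. Iterating $X_1'\ge\lambda\max_iX_1^i-1$ gives
\[
r/2\le\P\big(X_1<\lambda^{-n}(A_0+(1-\lambda)^{-1})\big)^{N^n}\qquad\text{for all }n.
\]
So $X_1$ is tight. Overflow implies $X_1'=M$, and otherwise $Y_1\le X_1'+1$. This proves the claims on overflow and on $Y_1$. For $A\ge1$, Lemma \ref{lem:coal}(iv) gives $\P(\lambda^2\sigma_2(X)\ge4A^2)\le2\P(Y_1>A)$.
\end{proof}

Fix $s_0$ with $s_*<s_0<\min\{Ns_*,s_*+1/4\}$. In the rest of the section, $\bar s\in(s_*,s_0]$ and $Q$ satisfy
\begin{equation}\label{eq:Q}
2N/Q<g(\bar s)-\bar s .
\end{equation}

\begin{lemma}\label{lem:dust}
Let $\epsilon_M\to0$, and let $X^\flat$ consist of the entries of $X$ that are at most $\epsilon_M$. Then $\P(\sigma_2(X^\flat)>\bar s)\to0$.
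\end{lemma}

\begin{proof}
Otherwise, pass to a subsequence on which this probability is bounded below. Call $s$ \emph{attained} if there are $p>0$ and $\epsilon_M'\to0$ with the following property: for large $M$, with probability at least $p$, we have $X\succeq z$ for some finite $z$ with $z_1\le\epsilon_M'$ and $\sigma_2(z)=s$. By scaling $z$, all smaller values are then attained with the same $p$. By assumption $\bar s$ is attained.

Let $s<N^a$ be attained. With probability at least $p^N$, the list $\lambda\bigoplus_iX^i$ dominates a finite $y$ with $y_1\le\epsilon_M'$, $\sigma_2(y)=N^{-a}s$ and $\sigma_1(y)\le NM$. By Lemma \ref{lem:coal}(i)--(ii), uniformly in such $y$, the list $\C_1(y)$ has largest entry $o_\P(1)$ and $\sigma_2=g(s)+o_\P(1)$. Rounding lowers $\sigma_2$ by at most $2\sigma_1(y)/(QM)\le2N/Q$. Without overflow, $X'\succeq\lfloor\C_1(y)\rfloor$ in the coupling of Proposition \ref{prop:mono}. Thus every positive value below $g(s)-2N/Q$ is attained, with probability $p^N/2$.

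The function $g(s)-s$ increases on $[s_*,N^a)$. By \eqref{eq:Q}, finitely many repetitions show that $N^a$ is attained, with some $p$. Now let $s\uparrow N^a$ in the previous paragraph. Arbitrarily large values are attained with the fixed probability $p^N/2$, contradicting the tightness of $\sigma_2(X)$.
\end{proof}

\subsection{Instability of dust}

Put $U(h)=u_X(h)\wedge\bar s$ and $f_M(h)=\E U(h)$. Let $U'$ and $U^i$ be the same function of $X'$ and $X^i$, and let $\bar U=N^{-1}\sum_iU^i$. Define
\[
\tilde\lambda=\lambda(1+g(\bar s)),\qquad\tilde g(s)=g(\bar s)-\frac{N^a(\bar s-s)}{1+2(\bar s-s)}.
\]
Both $g$ and $\tilde g$ are convex and increasing on $(-\infty,s_*+1/4]$.

\begin{lemma}\label{lem:hydro}
For every sequence $h=h_M\to\infty$,
\[
U'(h)\le g(\bar U(\lambda h))+o_\P(1),\qquad U'(h)\le\tilde g(\bar U(\tilde\lambda h))+o_\P(1).
\]
\end{lemma}

\begin{proof}
Take $\epsilon_M=h^{-1/3}$ and $y=\lambda\bigoplus_i(X^i)^\flat$. By Lemmas \ref{lem:large} and \ref{lem:dust}, we may ignore overflow and assume $\sigma_2((X^i)^\flat)\le\bar s$ for all $i$.

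At most $h^{2/3}\sum_i\sigma_2(X^i)$ clusters of $Y$ contain a vertex outside $y$, and each contributes at most $Y_1/h$ to $u_Y(h)$. The other clusters are clusters of $\C_1(y)$. Lemma \ref{lem:large} and Lemma \ref{lem:coal}(i)--(ii) therefore give
\[
U'(h)\le w+o_\P(1),\qquad w:=\E[u_{\C_1(y)}(h)\mid y]\le g(\bar s).
\]
Let $\bar u=N^{-1}\sum_iu_{(X^i)^\flat}$, so that $\bar u\le\bar U$ and $u_y(\cdot)=N^{-a}\bar u(\lambda\,\cdot)$. By Lemma \ref{lem:coal}(iii),
\begin{equation}\label{eq:w}
\frac w{1+w}\le N^{-a}\bar u\big(\lambda(1+w)h\big).
\end{equation}
As $\bar u$ is non-increasing, this gives $w\le g(\bar u(\lambda h))$, which is the first claim.

Put $k=1+g(\bar s)\ge N^a$, $\tau=(1+w)/k\le1$ and $D=\bar s-\bar u(\tilde\lambda h)\ge0$. Convexity gives $\bar u(\tau\tilde\lambda h)\le\bar s-\tau D$. Since $N^{-a}\bar s=1-1/k$, inequality \eqref{eq:w} yields
\[
1-\tau\ge kN^{-a}\tau^2D\ge\big(1-2(1-\tau)\big)D .
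\]
So $1-\tau\ge D/(1+2D)$, and $w=g(\bar s)-k(1-\tau)\le\tilde g(\bar u(\tilde\lambda h))$.
\end{proof}

\begin{lemma}\label{lem:nodust}
If $\bar s$ is close enough to $s_*$ and $Q$ satisfies \eqref{eq:Q}, then
\[
f_\infty:=\lim_{h\to\infty}\limsup_{M\to\infty}f_M(h)=0.
\]
\end{lemma}

\begin{proof}
Let $h=h_M\to\infty$ be any sequence. We prove two claims.

\smallskip
\noindent\textbf{Claim 1.} There are $c_1>0$ and $\theta_1<1$, depending only on $N,a,s_0$, such that $f_M(h)\le\theta_1f_M(\lambda h)+o(1)$ whenever $f_M(\lambda h)\le c_1$.

\noindent\textbf{Proof of Claim 1:} Evaluate all $U^i$ at $\lambda h$. By symmetry, $\E g(\bar U)=\E[U^1/(N^a-\bar U)]$. Since $U^i\le s_0<N^a$,
\[
\frac1{N^a-\bar U}\le\frac1{N^a-s_0/N}+C\sum_{i\ge2}U^i .
\]
The first term on the right is less than $1$, because $s_0<Ns_*$. The claim follows from independence and Lemma \ref{lem:hydro}.

\smallskip
\noindent\textbf{Claim 2.} Given $\zeta>0$, if $\bar s$ is close enough to $s_*$, depending only on $N,a,\zeta$, then $f_M(\lambda h)\le f_M(h)+\zeta+o(1)$.

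\noindent\textbf{Proof of Claim 2:} Let $F$ be continuous, convex and increasing on $[0,g(\bar s)]$. By Lemma \ref{lem:hydro} and Jensen's inequality,
\[
\E F(U(h))\le\E F(g(U(\lambda h)))+o(1),\qquad \E F(U(h))\le\E F(\tilde g(U(\tilde\lambda h)))+o(1).
\]
Fix integers $i,j\ge1$ and put $\tau=\lambda^{j+1}\tilde\lambda^i$. At $\bar s=s_*$, both $g$ and $\tilde g$ fix $s_*$, and $\tilde\lambda=N^{(a-1)/2}<1$. So for $\bar s$ close to $s_*$ we have $\tau\le1$, and all iterates below stay under $s_*+1/4$. Applying the first inequality $j$ times and the second $i$ times gives
\[
f_M(\lambda h)\le\E\big[g^{\circ j}\circ\tilde g^{\circ i}(U(\tau h))\big]+o(1).
\]
Take $\epsilon_M=h^{-1/3}$. Then $u_X(\tau h)-u_{X^\flat}(\tau h)\le h^{1/3}\sigma_2(X)/(\tau h)=o_\P(1)$. Convexity of $u_{X^\flat}$ and Lemma \ref{lem:dust} give $U(\tau h)\le\bar s-\tau(\bar s-U(h))+o_\P(1)$. The function
\[
H(s)=g^{\circ j}\circ\tilde g^{\circ i}\big(\bar s-\tau(\bar s-s)\big)
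\]
is convex on $[0,\bar s]$. Hence
\begin{equation}\label{eq:H}
f_M(\lambda h)\le\E H(U(h))+o(1)\le f_M(h)+\max\{H(0),H(\bar s)-\bar s\}+o(1).
\end{equation}

We evaluate this maximum at $\bar s=s_*$. There $H(s_*)=s_*$, and iterating the fractional linear map $\tilde g$ gives
\[
\frac1{s_*-\tilde g^{\circ i}(s_*-\tau s_*)}=\frac1{\lambda^{j+1}(N^a\tilde\lambda)^is_*}+\frac{2(1-N^{-ai})}{s_*}.
\]
Since $d<3\alpha$, we have $N^a\tilde\lambda=N^{(3a-1)/2}>1$. Thus $H(0)\to g^{\circ j}(s_*/2)$ as $i\to\infty$, and this tends to $0$ as $j\to\infty$. Choose $j$ and then $i$ so that $H(0)<\zeta$. By continuity, the maximum in \eqref{eq:H} is at most $\zeta$ for $\bar s$ close to $s_*$. This proves Claim 2.

\smallskip
Take $\zeta=(1-\theta_1)c_1/4$, and suppose $f_\infty>0$. Each $f_M$ is non-increasing. A diagonal argument gives a subsequence and $h_M\to\infty$ along which $f_M(h_M)$ and $f_M(\lambda h_M)$ both tend to $f_\infty$. If $f_\infty<c_1$, this contradicts Claim 1. If $f_\infty\ge c_1$, enlarge $h_M$ until $f_M(\lambda h_M)=c_1/2$. This is possible because $f_M$ is continuous and vanishes at infinity. The two claims then give $c_1/2\le\theta_1c_1/2+\zeta$, which is false.
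\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
Choose $\bar s$ and then $Q$ as in Lemma \ref{lem:nodust}. Tightness follows from Lemmas \ref{lem:order}(ii), \ref{lem:large} and \ref{lem:nodust}. In particular $V(X)$ is tight.

Take an integer $p\ge2$ with $\theta N^{1/p}<1$. The norms $\|V\|_p$ in $L^p(\mu_M)$ are finite, since $\Omega_M$ is finite. Expanding the power gives $\E(\sum_iV(X^i))^p\le N\|V\|_p^p+N^p\|V\|_{p-1}^p$. By \eqref{eq:path} and H\"older's inequality, for every $A>0$,
\[
\|V\|_p\le\theta N^{1/p}\|V\|_p+N\Big(A+\mu_M(V>A)^{1/(p(p-1))}\|V\|_p\Big)+\omega p .
\]
For $A$ large, the total coefficient of $\|V\|_p$ on the right is bounded by a constant less than $1$, uniformly in $M$. This bounds $\|V\|_p$ for all large $p$, hence for all $p$.
\end{proof}

\section{Critical Orbit for Large Side Length}\label{sec:large}

In this section $a$ is fixed and $N$ is large. We first confine the critical orbit to a class of concentrated laws, and then compare two orbits in this class.

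Put
\[
t=N^a,\qquad\eps=N^{-(1-a)/2},\qquad\varrho=N^{-(3a-1)/2},\qquad\kappa=\tfrac18\min\{1-a,3a-1\}.
\]
Then $\eps,\varrho\le N^{-4\kappa}$, and
\begin{equation}\label{eq:scales}
t\lambda=\eps,\qquad 1/t=\eps\varrho,\qquad\lambda=\eps^2\varrho,\qquad1/N=\eps\lambda=\eps^3\varrho .
\end{equation}
Fix $0<\eta\le\kappa/20$ and put $B=N^\eta$. Constants $c,C$ and implicit constants depend only on $a$ and $\eta$. A quantity is \emph{negligible} if it is $O(N^{-m})$ for every $m$.

We divide all masses by $\sqrt t$. The renormalization map becomes the map $\hat\R$ given by
\begin{equation}\label{eq:Z}
Z'=\C_t\big(\lambda(Z^1\oplus\dots\oplus Z^N)\big).
\end{equation}
Let $\mu_n^\beta$ be the law of $X_n^\beta/\sqrt t$. For finite $z$ and $x$, let $z*x$ be defined like $\C_t(z\oplus\lambda x)$, but with no edges between two entries of $z$. Then $\C_t(y\oplus\lambda x)$ has the law of $\C_t(y)*x$.

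\subsection{Confinement of critical orbit}

Define the increasing functions
\[
v(x)=2V_B(x)/B,\qquad w(x)=\exp\big(v(x)^{\eta/4}\big).
\]
By \eqref{eq:V1}, $\sigma_2\le V_2\le v$. Call $x$ \emph{moderate} if $v(x)\le B^2$.

\begin{definition}
A law $\mu$ supported on finitely many finite lists is \emph{regular} if
\[
\int w\,d\mu\le N,\qquad\int\sigma_3\,d\mu\in[\tfrac23,\tfrac32],\qquad G(\mu):=\frac{2(\int\sigma_2\,d\mu-1)}{\eps\int\sigma_3\,d\mu}\in[\tfrac12,2].
\]
It is \emph{centred} if both $\mu$ and $\hat\R\mu$ are regular. A list $z$ is \emph{$G$-good} if
\[
|z_1-G|\le N^{-\kappa},\qquad z_2\le B^3\varrho,\qquad\sum_{j\ge2}z_j^2\le B^3\varrho .
\]
\end{definition}

\begin{proposition}\label{prop:shoot}
For large $N$ there are nested intervals $I_n=[\beta_n^-,\beta_n^+]$, $n\ge0$, with $\beta_n^-<\beta_c<\beta_n^+$, such that $\mu_n^\beta$ is regular for $\beta\in I_n$, and $G(\mu_n^\beta)$ equals $1/2$ at $\beta_n^-$ and $2$ at $\beta_n^+$. In particular, every $\mu_n^{\beta_c}$ is centred.
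\end{proposition}

Two lemmas are needed. The first describes a barely supercritical graph and is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:giant}
In \eqref{eq:Z}, let the children be independent and finite, with $\sigma_2(Z^i)\le B^2$. Put $m_p=N^{-1}\sum_i\E\sigma_p(Z^i)$. Suppose that $m_3\in[\frac12,2]$ and $G:=2(m_2-1)/(\eps m_3)\in[\frac13,3]$. Then, for large $N$, the list $Z'$ is $G$-good with probability at least $1-e^{-B}$, and
\begin{equation}\label{eq:pairs}
\E\sum_{j\ne l}(Z_j'Z_l')^2\ge c\varrho .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:tails}
In \eqref{eq:Z}, let the children be independent with regular laws, except that $Z^N$ may be a fixed finite list $x$. If no child is fixed, put $x=0$ below.
\begin{enumerate}
\item For each $p\ge1$ and all large $N$, $\E w(9Z')^p\le C_p\,w(x)^{1/4}$.
\item If $x$ is moderate, then \eqref{eq:pairs} holds, and $Z'$ is $G$-good outside an event of negligible probability. Here $G$ is a number within $N^{-\kappa}$ of the convex hull of the values $G(\cdot)$ of the regular laws.
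\end{enumerate}
\end{lemma}

\begin{proof}
Under a regular law, $\E[w^{1/2};v>B^2]\le N\exp(-B^{\eta/2}/2)$ is negligible. So replacing the immoderate random children by $0$ changes $m_2$ and $m_3$ negligibly. Replacing one child by a fixed moderate list changes them by $O(B^3/N)$, and hence changes $G$ by $O(B^3\lambda)$. Lemma \ref{lem:giant} applies after these replacements.

(i). By \eqref{eq:V2}, \eqref{eq:V4} and $Nt\lambda^2=1$, for any children we have
\begin{equation}\label{eq:crude}
V_b(Z')\le\sum_iV_2(Z^i)+\EE\le\sum_iv(Z^i)+\EE\qquad(b\le t).
\end{equation}
Let $J$ index the immoderate random children together with the fixed child, if there is one. Let $z$ be the output \eqref{eq:Z} when the children in $J$ are replaced by $0$. By Lemma \ref{lem:giant} and \eqref{eq:V3}, $v(16z)\le C$ outside an event of probability $e^{-B}$. By \eqref{eq:crude}, always $v(16z)\le NB^2+\EE$. Since $(NB^2)^{\eta/4}\le\sqrt B$, each moment of $w(16z)$ is bounded uniformly in $N$.

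Now $Z'=z*y$ with $y=\bigoplus_{i\in J}Z^i$. For this graph and $b=81B$, the exponent in \eqref{eq:FK} is at most
\[
\tfrac b2(S_z+\lambda S_y)^2+\eps S_zS_y+\tfrac1{2N}S_y^2\le\tfrac{3b}2S_z^2+\eps S_y^2 .
\]
Thus $V_b(Z')\le V_{3b}(z)+V_{2\eps}(y)+\EE$. If $|J|\le1/\eps$, then $V_{2\eps}(y)\le\sum_{i\in J}v(Z^i)$ by \eqref{eq:V2}. Otherwise we use \eqref{eq:crude}. In both cases
\[
v(9Z')\le v(16z)+NB^2\mathbf 1\{|J|>1/\eps\}+\EE+\frac2B\sum_{i\in J}v(Z^i).
\]
A union bound gives $\P(|J|>1/\eps)\le e^{-B}$. The function $s^{\eta/4}$ is subadditive. So, for large $N$, $w(9Z')^p\le T^p\prod_{i\in J}w(Z^i)^{1/4}$, where each moment of $T$ is bounded uniformly in $N$. The product of $w(Z^i)^{1/2}$ over the random children in $J$ has mean at most $2$, by independence and the first line of the proof. The Cauchy--Schwarz inequality gives (i).

(ii). Outside an event of negligible probability all children are moderate. Apply Lemma \ref{lem:giant}, noting that a ratio of sums with positive denominators lies between the extreme ratios. By (i), the exceptional event changes \eqref{eq:pairs} negligibly.
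\end{proof}

For a regular law $\mu$, Lemma \ref{lem:tails} gives
\begin{equation}\label{eq:mom}
\int w\,d\hat\R\mu\le C,\qquad\int\sigma_p\,d\hat\R\mu=G(\mu)^p+O(N^{-\kappa})\quad(p=2,3).
\end{equation}
Regular laws have $\int\sigma_2=1+O(\eps)$. Hence
\begin{equation}\label{eq:centred}
G(\mu)=1+O(N^{-\kappa})\qquad\text{if $\mu$ is centred.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:shoot}]
The law $\mu_0^\beta$ is the point mass at a list with the single entry $s=\sqrt{\beta/t}$. Here $G=2(s^2-1)/(\eps s^3)$, so $I_0$ exists, with $s=1+O(\eps)$.

Suppose $I_n$ is given. By \eqref{eq:mom}, $\int\sigma_2\,d\mu_{n+1}^\beta$ is close to $1/4$ at $\beta_n^-$ and close to $4$ at $\beta_n^+$. So the continuous function $G(\mu_{n+1}^\beta)$ passes from below $1/2$ to above $2$. Let $I_{n+1}$ be a subinterval on which it stays in $[1/2,2]$ and has the required endpoint values. On $I_{n+1}$ we have $\int\sigma_2\,d\mu_{n+1}^\beta=1+O(\eps)$. Then \eqref{eq:mom} gives $\int\sigma_3\,d\mu_{n+1}^\beta=1+O(N^{-\kappa})$, and $\mu_{n+1}^\beta$ is regular.

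At $\beta=\beta_n^-$ we have $\E\sigma_2(X_{n+1}^\beta)\le t/3\le s_*/2$. By \eqref{eq:mf},
\begin{equation}\label{eq:sub}
\E\sigma_2\big(X_m^{\beta_n^-}\big)\le s_*N^{-a(m-n-1)}\qquad(m>n).
\end{equation}

At $\beta=\beta_n^+$ we have $\mu_{n+1}^\beta(z_1\ge1.9)\ge0.9$. Suppose a law satisfies $\mu(z_1\ge A)\ge0.9$ for some $A\ge1.9$. With probability tending to one as $N\to\infty$, at least $0.8N$ children have an entry of size at least $A$. These entries are joined at rate at least $3.6/N$. By the Erd\H os--R\'enyi theorem \cite{ER}, with probability tending to one, at least $N/2$ of them lie in one cluster. Its mass is at least $N\lambda A/2\ge2A$. Thus $\hat\R\mu(z_1\ge2A)\ge0.9$ for large $N$, uniformly in $A$. Hence $\E\sigma_2(X_m^{\beta_n^+})\to\infty$ as $m\to\infty$.

By Proposition \ref{prop:mono}, $\E\sigma_2(X_m^\beta)$ increases with $\beta$. So (H1) gives $\beta_n^-<\beta_c<\beta_n^+$.
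\end{proof}

\subsection{Expansion and contraction}

A \emph{test function} is a symmetric function $F$ of finite non-negative lists with the following properties. It is unchanged by appending zeros, it is $C^4$ on each $[0,\infty)^m$, it satisfies $\partial_iF=0$ on $\{x_i=0\}$, and
\[
\|F\|:=\sup_{2\le k\le4}\ \sup_{x,\,i_1,\dots,i_k}\frac{|\partial_{i_1}\cdots\partial_{i_k}F(x)|}{w(x)}<\infty .
\]
Then $|\partial_iF(x)|\le x_iw(x)\|F\|$. Put $\Pi(F)=\frac12\partial_1F(1,0,\dots)$, so that $\Pi(\sigma_2)=1$. For two laws define
\[
A=\Big|\int\sigma_2\,d(\mu-\nu)\Big|,\qquad D=\sup\Big\{\Big|\int F\,d(\mu-\nu)\Big|:\|F\|\le1,\ \Pi(F)=0\Big\}.
\]
Both are finite for regular laws. Subtracting $\Pi(F)\sigma_2$ from $F$ shows that every test function satisfies
\begin{equation}\label{eq:dual}
\Big|\int F\,d(\mu-\nu)\Big|\le C\|F\|(A+D).
\end{equation}

\begin{proposition}\label{prop:cone}
Let $N$ be large and $\mu,\nu$ centred. Let $A',D'$ be the above quantities for $\hat\R\mu$ and $\hat\R\nu$.
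\begin{enumerate}
\item If $A\ge\eps N^{\kappa/2}D$, then $cA/\eps\le A'\le CB^3A/\eps$ and $D'\le A'$.
\item If $A\le\eps N^{\kappa/2}D$, then $D'\le D/2$.
\end{enumerate}
\end{proposition}

The reason is that one child acts on the output mainly through its sum of squares.

\begin{lemma}\label{lem:infl}
Let $z=\C_t(\lambda\bigoplus_{i<N}Z^i)$, where the $N-1$ children are independent with centred laws. For a test function $F$ put
\[
f(x)=N\,\E F(z*x),\qquad\vartheta=|\Pi(F)|+N^{-\kappa}\|F\|.
\]
Then $f=f(0)+\Lambda\sigma_2+R$, where $|\Lambda|\le CB^3\vartheta/\eps$ and $R$ is a test function with $\|R\|\le CB^3\vartheta$. If $F=\sigma_2$, then $\Lambda\ge c/\eps$.
\end{lemma}

\begin{proof}
The main step is the bound
\begin{equation}\label{eq:der}
|\partial_{i_1}\cdots\partial_{i_k}f(x)|\le CB^3\eps^{k-3}\vartheta\,w(x)^{1/2}\qquad(2\le k\le4).
\end{equation}

\noindent\textbf{Step 1: differentiation.} Write $Z'=z*x$. The variable $x_i$ enters through the mass $\lambda x_i$ of vertex $i$ and through the rates of its edges. An edge from $i$ to a vertex of mass $y$ has rate $\eps x_iy$. In particular, the edge between two vertices $i,j$ of $x$ has rate $\eps\lambda x_ix_j$. Differentiating an expectation in the rate of an edge $e$ inserts the increment $\Delta_e$ caused by adding $e$.

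Call the clusters of $Z'$ containing $i_1,\dots,i_k$ \emph{marked}; a marked cluster may have mass zero. Apply the chain rule and group the other endpoints of the edges by cluster. The derivative in \eqref{eq:der} is a sum of boundedly many terms $N\E T$, where
\begin{equation}\label{eq:T}
T=\lambda^p(\eps\lambda)^q\eps^r\sum_{l_1,\dots,l_r}Z'_{l_1}\cdots Z'_{l_r}\;\partial^p\Delta_{e_1}\cdots\Delta_{e_{q+r}}F(Z'),\qquad p+2q+r=k .
\end{equation}
Here $\partial^p$ stands for $p$ derivatives in the masses of marked clusters. Of the edges, $q$ join marked clusters, and the others join a marked cluster to the clusters $l_1,\dots,l_r$. The product of increments is the alternating sum of $F$ over the mergers along subsets of these edges, viewed as a function of the cluster masses. For $k=1$ the same formula shows that $\partial_if=0$ on $\{x_i=0\}$.

Call a cluster a \emph{leaf} if it is not marked, is not the largest cluster, and occurs exactly once among $l_1,\dots,l_r$. Merging a leaf $l$ with a marked cluster $j$ amounts to moving its mass to $j$. So its increment is the integral of $\partial_j-\partial_l$ over an interval of length $Z_l'$. Rewrite the increments of all leaves in this way, and let $n$ be $p$ plus the number of leaves. If $n\ge1$, the integrand is a sum of boundedly many $n$-th derivatives of $F$, with $n\le4$. If $n=0$, expand all increments but one. Write the last one as an integral of first derivatives, by moving the smaller of the two masses to the larger.

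Every list at which $F$ is now differentiated arises by redistributing mass among at most eight entries of $Z'$. It is therefore $\preceq9Z'$. Split the sum in \eqref{eq:T} according to which indices coincide and which are marked or largest. Each leaf then contributes $\sum_{l\ge2}(Z_l')^2$. Every other freely summed cluster contributes $\sum_{l\ge2}(Z_l')^m$ for some $m\in\{2,3,4\}$. Each occurrence of a marked or largest cluster contributes at most $Z_1'$. Fixed powers of $\sigma_2$ are bounded by $Cw$, so in all cases
\begin{equation}\label{eq:Tcrude}
|T|\le C\|F\|\,w(9Z')^2 .
\end{equation}

\noindent\textbf{Step 2: good outputs.} Suppose $Z'$ is $G$-good with $G=1+O(N^{-\kappa})$, and put $\hat\varrho=B^3\varrho\le N^{-\kappa}$. Each list $y$ from Step 1 has $y_1=1+O(N^{-\kappa})$, $y_2\le C\hat\varrho$ and $\sum_{j\ge2}y_j^2\le C\hat\varrho$. Also $w(y)\le C$ by \eqref{eq:V3}. For $j\ge2$ we get $|\partial_jF(y)|\le C\hat\varrho\|F\|$. Since $\partial_j\partial_1F$ vanishes on $\{y_j=0\}$, integrating twice in each $y_j$ gives
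\[
|\partial_1F(y)-2\Pi(F)|\le C\|F\|\Big(|y_1-1|+\sum_{j\ge2}y_j^2\Big).
\]
Thus all first derivatives at $y$ are $O(\vartheta)$, and those of orders two to four are $O(\|F\|)$.

We have $\lambda\le\eps\hat\varrho$, each leaf contributes at most $\hat\varrho$, and the other clusters contribute $O(1)$. If $n\ge2$, the corresponding part of $T$ is therefore at most $C\eps^k\hat\varrho^2\|F\|$. If $n=1$, it is at most $C\eps^k\hat\varrho\vartheta$. If $n=0$, the mass moved is $O(\hat\varrho)$, and we get the same bound. Since $\hat\varrho\|F\|\le\vartheta$, equation \eqref{eq:scales} gives
\[
N|T|\le CN\eps^k\hat\varrho\,\vartheta=CB^3\eps^{k-3}\vartheta .
\]

If $x$ is moderate, Lemma \ref{lem:tails}(ii) and \eqref{eq:centred} show that this applies outside an event of negligible probability. By \eqref{eq:Tcrude}, Lemma \ref{lem:tails}(i) and Cauchy--Schwarz, that event contributes a negligible multiple of $\|F\|w(x)^{1/2}$. If $x$ is not moderate, then $N\E|T|\le CN\|F\|w(x)^{1/4}$, which is again such a multiple. As $\vartheta\ge N^{-\kappa}\|F\|$, this proves \eqref{eq:der}.

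\smallskip
\noindent\textbf{Step 3: the remainder.} Put $\Lambda=\frac12\partial_1^2f(0)$. Then \eqref{eq:der} bounds $\Lambda$ and the third and fourth derivatives of $R$. For $i\ne j$, the derivative $\partial_i\partial_jR$ vanishes on $\{x_i=0\}$, and we integrate once in $x_i$. The derivative $\partial_i^2R$ vanishes at $0$, and $\partial_j\partial_i^2R$ vanishes on $\{x_j=0\}$. Here we integrate once in $x_i$ and twice in each other variable. So all second derivatives of $R$ are at most
\[
CB^3\vartheta\,(1+\sigma_2(x))\,w(x)^{1/2}\le CB^3\vartheta\,w(x).
\]

Finally, let $F=\sigma_2$ and $p_j=1-e^{-\eps sz_j}$. Then
\[
f(s,0,\dots)-f(0)=N\,\E\Big[\lambda^2s^2+2\lambda s\sum_jz_jp_j+\sum_{j\ne l}z_jz_lp_jp_l\Big].
\]
Lemma \ref{lem:tails}(ii), with the fixed child $0$, gives $\Lambda\ge N\eps^2\E\sum_{j\ne l}z_j^2z_l^2\ge cN\eps^2\varrho=c/\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
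Replacing the children one at a time gives
\[
\int F\,d(\hat\R\mu-\hat\R\nu)=\frac1N\sum_{i=1}^N\int f_i\,d(\mu-\nu).
\]
Here $f_i$ is the function of Lemma \ref{lem:infl} for $i-1$ children of law $\mu$ and $N-i$ children of law $\nu$. Apply that lemma and \eqref{eq:dual}, first to $F=\sigma_2$ and then to $F$ with $\Pi(F)=0$. We obtain
\[
\frac c\eps A-CB^3(A+D)\le A'\le CB^3\Big(\frac A\eps+D\Big),\qquad D'\le CB^3N^{-\kappa}\Big(\frac A\eps+D\Big).
\]
Both assertions follow, since $B^3N^{-\kappa/2}\to0$.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
(i). Fix $Q$ as in Proposition \ref{prop:tight}, and let $\mu_M\to\mu$ along a subsequence. Then $\R\mu_M\to\R\mu$, so the variables $Y$ in \eqref{eq:step} are tight in $\Omega$. By Lemma \ref{lem:order}(ii),
\[
\|Y-\lfloor Y\rfloor\|_2^2\le2u_Y(QM)\to0\quad\text{in probability.}
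\]
The probability of overflow tends to zero, and $\Gamma Y$ has law $\mu_M$. Hence $\R\mu=\mu$. By lower semicontinuity, $V$ has all moments under $\mu$, and so does $\sigma_2$.

By \eqref{eq:low}, every fixed point $\nu$ of $\R_M$ or $\R$ with $0<\V(\nu)<\infty$ satisfies
\begin{equation}\label{eq:gap}
\nu(\sigma_2\ge\zeta_0)\ge(1-\theta')/N^2 .
\end{equation}
This condition is weakly closed, so $\mu\ne\delta_0$.

The set $S=\{\nu:\nu\le\mu\}$ is compact, and $\R S\subset S$. By uniform integrability, $\Sigma(\nu)=\int\sigma_2\,d\nu$ is continuous on $S$, and it is strictly increasing. By \eqref{eq:gap}, the non-zero fixed points in $S$ form a compact set. Let $\mu_*$ minimise $\Sigma$ on this set. It has all moments because $\mu_*\le\mu$. Also $\mu_*(\{0\})=\mu_*(\{0\})^N$, so $\mu_*(\{0\})=0$.

(ii). Monotone sequences in $S$ converge, because $S$ is compact and the order is closed. For $0<c<1$, Proposition \ref{prop:mono} shows that $\nu_n^c=\R^n(c\mu_*)$ decreases in $n$. Its limit is a fixed point with $\Sigma<\Sigma(\mu_*)$, hence is $\delta_0$. Let $n_c$ be the first $n$ with $\Sigma(\nu_n^c)\le\Sigma(\mu_*)/2$. By continuity of $\R$, $n_c\to\infty$ as $c\uparrow1$.

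Along a subsequence, $\nu_{n_c+n}^c\to\nu_n$ for every $n\in\mathbb Z$. The limit is a decreasing entire orbit below $\mu_*$, with
\[
\Sigma(\nu_0)\le\Sigma(\mu_*)/2\le\Sigma(\nu_{-1}).
\]
Its forward and backward limits are fixed points below $\mu_*$. By the choice of $\mu_*$, they are $\delta_0$ and $\mu_*$ respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Take $\eta=\kappa/20$ and $N$ large. Let $A_n,D_n$ refer to the pair $\mu_{n+1}^{\beta_c},\mu_n^{\beta_c}$. These laws are centred by Proposition \ref{prop:shoot}, so $A_n\le1$.

Suppose $A_n>\eps N^{\kappa/2}D_n$ for some $n$. Since $\eps N^{\kappa/2}\le1$, Proposition \ref{prop:cone}(i) then applies at all later steps and gives $A_m\to\infty$. This is impossible. Hence case (ii) always applies, and
\[
A_n\le D_n\le2^{-n}D_0 .
\]
By \eqref{eq:dual}, $\int F\,d\mu_n^{\beta_c}$ converges for every test function $F$.

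The functions $\exp(-\sum_{p=2}^mc_p\sigma_p)$ with $c_p\ge0$ are test functions, and they are bounded and continuous on $\Omega$. Their integrals determine the joint law of $(\sigma_p)_{p\ge2}$, and this sequence determines the point of $\Omega$. So the orbit, which is tight by (H2), has only one limit point. The limit is non-zero by (H2) and is fixed by continuity of $\R$. Tightness in $\ell^p$ gives the convergence in $\ell^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Fix $\eta\in(0,\kappa/20]$ and take $N$ large. For $n\ge1$ put $\beta=\beta_n^-$, and let $A_m,D_m$ refer to the pair $\mu_m^{\beta_c},\mu_m^\beta$. Both laws are centred for $m<n$. We have $A_0=(\beta_c-\beta)/t$ and $D_0\le CA_0$. Proposition \ref{prop:cone}(i) gives
\[
(c/\eps)^n\le A_n/A_0\le(CB^3/\eps)^n .
\]
At step $n$, both laws have $\int\sigma_3=1+O(N^{-\kappa})$. Their values of $G$ are $1+O(N^{-\kappa})$ and $1/2$. Hence $c\eps\le A_n\le C\eps$. It follows that $\beta_n^-\uparrow\beta_c$, and that every limit point of $\log(1/(\beta_c-\beta_n^-))/(n\log N)$ lies within $3\eta+C/\log N$ of $(1-a)/2$.

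The mean volume of the cluster of the origin, using only edges of level at most $m$, is $\beta^{-1}N^{am}\E\sigma_2(X_m^\beta)$. It increases to $\E_\beta|K|$. Regularity of $\mu_n^\beta$ and \eqref{eq:sub} give
\[
N^{a(n+1)}\le\beta\,\E_\beta|K|\le N^{a(n+2)}\qquad(\beta=\beta_n^-).
\]
Since $\E_\beta|K|$ increases with $\beta$, we can interpolate between consecutive $\beta_n^-$. Thus $a/\gamma^\pm(L)$ lie within $3\eta+C/\log N$ of $(1-a)/2$. Let $L\to\infty$ and then $\eta\to0$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:coal}}\label{app:A}

(i). Let $Y$ list the cluster masses of any finite graph with independent edges. Given the cluster of a vertex, the remaining graph is an independent percolation on a subset of the vertices. Hence, for admissible $\varphi$ and $\psi$,
\begin{equation}\label{eq:BK}
\E\sum_{j\ne l}\varphi(Y_j)\psi(Y_l)\le\E\sum_j\varphi(Y_j)\;\E\sum_l\psi(Y_l).
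\end{equation}
In particular $\Var\sum_j\varphi(Y_j)\le\E\sum_j\varphi(Y_j)^2$, which gives (i).

(ii). Put $m_p(s)=\E\sigma_p(\C_s(x))$, $\sigma=\sigma_2(x)$ and $k=1-s\sigma$. Clusters of masses $y,y'$ merge at rate $yy'$. So \eqref{eq:BK} gives
\[
m_2^2-m_4\le m_2'\le m_2^2,\qquad m_3'\le3m_2m_3,\qquad m_4'\le4m_2m_4+3m_3^2 .
\]
Integrating in turn, $m_2\le\sigma/k$, $m_3\le x_1\sigma/k^3$ and $m_4\le3x_1^2\sigma/k^5$. The deficit $e=\sigma/k-m_2$ satisfies $(k^2e)'\le k^2m_4$. Hence $e\le2x_1^2/k^4$.

The inequality $m_2'\le m_2^2$ also holds from the random initial list $\lambda\bigoplus_iX^i$, where the $X^i$ are independent copies of $X_n^\beta$, because the whole graph has independent edges. Integrating gives $1/s_{n+1}\ge N^a/s_n-1$, which is \eqref{eq:mf}.

(iii). Join each vertex $i$ to a ghost vertex at rate $hx_i$. The mean mass connected to the ghost is $hw$. Condition on the graph without $i$ and apply Jensen's inequality. This shows that $i$ is connected to the ghost with probability at most $1-e^{-x_i(h+hw)}$. Multiply by $x_i$ and sum.

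(iv). In a state $y$ with $y_1\le A$ and $\sigma=\sigma_2(y)\ge4A^2$, the quantity $1/\sigma_2$ decreases at mean rate
\[
\sum_{j<l}\frac{2y_j^2y_l^2}{\sigma(\sigma+2y_jy_l)}\ge\frac{\sigma-A^2}{\sigma+2A^2}\ge\frac12 .
\]
Both $y_1$ and $\sigma_2$ increase with time. Therefore $\frac12\P(Y_1\le A)\le1/\sigma_2(x)$.\qed

\section{Proof of Lemma \ref{lem:giant}}\label{app:B}

Let $(z_j)$ be the entries of all children, and put $y_j=\lambda z_j$. Given these, let $\xi_j$ be independent exponential variables with rates $ty_j=\eps z_j$, and put
\[
W(s)=\sum_jy_j\mathbf 1\{\xi_j\le s\}-s .
\]
The lengths of the excursions of $W$ above its past infimum have the law of $Z'=\C_t(y)$. This is the breadth-first walk of \cite{Al}, in the form of Limic \cite[Section 2]{Li}. Each exceptional event below has probability at most $N^Ce^{-cB^2}$. We use \eqref{eq:scales} throughout.

\smallskip
\noindent\textbf{The giant cluster.} By Hoeffding's inequality we may assume
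\[
\Big|N^{-1}\sum_jz_j^p-m_p\Big|\le B^4N^{-1/2}\le B^4\eps N^{-4\kappa}\qquad(p=2,3).
\]
Condition on the children. For $0\le s\le4$, Taylor's formula shows that $W(s)$ has mean $\frac12\eps m_3s(G-s+O(N^{-3\kappa}))$. Its variance is at most $3\eps^2\varrho s$, and its summands are at most $\eps^2\varrho B$. Apply Bernstein's inequality on a grid of mesh $\eps\varrho$, and interpolate using the monotonicity of $W(s)+s$. Outside an exceptional event, uniformly on $[0,4]$,
\[
W(s)=\tfrac12\eps m_3s\big(G-s+O(N^{-3\kappa})\big)+O\big(B\eps\sqrt{\varrho(s\vee\varrho)}\big).
\]
Put $\hat\varrho=B^3\varrho$. Then $W\ge-CB^3\eps\varrho$ on $[0,\hat\varrho]$ and $W>0$ on $[\hat\varrho,G-N^{-\kappa}/2]$. Moreover $W(G+N^{-\kappa}/2)\le-c\eps N^{-\kappa}$.

Let $\tau$ be the first time after $\hat\varrho$ at which $W$ equals its past infimum. It follows that $|\tau-G|\le N^{-\kappa}/2$, and that the excursion ending at $\tau$ starts before $\hat\varrho$. Its length is within $N^{-\kappa}$ of $G$. The earlier excursions have total length at most $\hat\varrho$, so their squares sum to at most $\hat\varrho^2\le\varrho$.

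\smallskip
\noindent\textbf{The remaining clusters.} Let $y^\circ=(y_j:\xi_j>\tau)$. Since $\tau$ is a stopping time, given the past the later excursions have the law of $Y=\C_t(y^\circ)$. We have
\[
t\sigma_2(y^\circ)=N^{-1}\sum_jz_j^2-N^{-1}\sum_jz_j^2\mathbf 1\{\xi_j\le\tau\}.
\]
The first term is $1+\frac12\eps m_3G(1+o(1))$. With a fixed time $s\le4$ in place of $\tau$, the second sum has mean $\eps m_3s(1+o(1))$ and summands at most $B^2/N$. Chernoff bounds at $s=0.99G$ and $s=1.01G$ show that, outside an exceptional event,
\[
k:=1-t\sigma_2(y^\circ)\in[c\eps,C\eps].
\]
Condition on a past up to time $\tau$ for which this bound and the conclusions on the excursions hold.

By Lemma \ref{lem:coal}(ii), $\E\sigma_2(Y)\ge c\varrho-CB^2\varrho^2$. Since the giant has mass at least $1/4$, this proves \eqref{eq:pairs}.

Next take $b=kt/2\ge c/\varrho$. By \eqref{eq:V1}, \eqref{eq:V4} and \eqref{eq:V3},
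\[
\E e^{b\sigma_2(Y)/2}\le\big(1-(b+t)\sigma_2(y^\circ)\big)^{-1/2}\le(2/k)^{1/2}.
\]
So $\sigma_2(Y)\le B^2\varrho$ outside an exceptional event.

Finally, the cluster of a vertex $j$ of $y^\circ$ is dominated by the branching process in which type $i$ has a Poisson number of children of type $l$, with mean $ty_iy_l$. Put $H=k/(2\lambda B)$ and $h=kH/2\ge c/(B\varrho)$. Since $Hy_l\le k/2$, summing over the vertices of $y^\circ$ gives
\[
h+t\sum_ly_l(e^{Hy_l}-1)\le h+(1-k)(1+k/2)H\le H .
\]
By induction over generations, the mass $T_j$ of the cluster of $j$ satisfies $\E e^{hT_j}\le e^{Hy_j}$. Therefore
\[
\E\sum_lY_l(e^{hY_l}-1)=\sum_jy_j(\E e^{hT_j}-1)\le H/t\le C .
\]
So $Y_1\le B^3\varrho$ outside an exceptional event. Together these bounds show that $Z'$ is $G$-good with probability at least $1-e^{-B}$.\qed

\end{document}
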